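\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{times}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{remark}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\disc}{\operatorname{disc}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\hh}{\hat h}
\newcommand{\hc}{\hat h_{\mathrm{crit}}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cS}{\mathcal{S}}

\begin{document}
\title{Galois uniformity in dynamics of every degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a uniform open image theorem for the arboreal Galois representations of rational maps of any degree $d\geq2$. It applies to maps with monodromy group $S_d$ and one independent simple critical point, at every base point satisfying two necessary conditions. The index of the image is bounded in terms of $d$ and a single ratio of heights, and no form of stability is assumed. The theorem is unconditional over function fields of characteristic zero. Over number fields it holds, with finitely many exceptions, under Vojta's conjecture.
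\end{abstract}

Serre's open image theorem has a harder companion, which asks for a bound on the index that does not depend on the elliptic curve. The same two problems arise for the Galois action on the iterated preimages of a point under a rational map. Hindes \cite{Hin} obtained a uniform bound for a large class of stable quadratic polynomials with coefficients in $k[t]$. He suggested that such results should persist over other function fields, over number fields, and without stability. We pursue the three suggestions together, in every degree.

We begin with notation. Let $K$ be a number field, or the function field of a curve over an algebraically closed field $k$ of characteristic zero. (Other constant fields are covered too, since extending the constants can only shrink a Galois group.) Let $g(K)$ be $\log|\disc K|$ in the first case and the genus in the second. For a place $v$ we write $v(u)=-\log|u|_v$, with the usual normalization for which $\sum_v v(u)=0$, and $v^+=\max(v,0)$. Let $\pi_v$ be the least positive value of $v$, with $\pi_v=0$ if $v$ is archimedean. The \emph{weight} of a set $\Pi$ of places is $\wt(\Pi)=\sum_{v\in\Pi}\pi_v$. Over a finite extension $L$ we divide $v$, $\pi_v$ and $g(L)$ by $[L:K]$. This defines the height $h$ on projective spaces over $\bar K$.

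Let $\phi\in K(x)$ have degree $d\geq2$. We write $h(\phi)$ for the height of its vector of coefficients, $\hh$ for its canonical height, and $\hc(\phi)$ for the sum of $\hh(c)$ over the critical points $c$. Let $\alpha\in\PP^1(K)$ be a point that is not \emph{postcritical}, that is, not of the form $\phi^j(c)$ with $c$ critical and $j\geq1$. The sets $\phi^{-n}(\alpha)$ are the levels of a $d$-ary rooted tree $T_\infty$, whose truncation at level $n$ is $T_n$. Two vertices with the same parent are \emph{siblings}. Put $K_n=K(\phi^{-n}(\alpha))$ and
\[G_\infty(\phi,\alpha)=\varprojlim\Gal(K_n/K)\subseteq\Aut(T_\infty).\]

\begin{definition}
Level $n$ is \emph{maximal} if $\Gal(K_n/K_{n-1})\cong (S_d)^{d^{n-1}}$.
\end{definition}

\begin{definition}
A \emph{periodic curve} is an irreducible curve in $\PP^1\times\PP^1$ over $\bar K$ that is mapped to itself by an iterate of $\phi\times\phi$.
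\end{definition}

\begin{definition}
The pair $(\phi,\alpha)$ is \emph{admissible} if the following hold.
\begin{enumerate}
\item[(a)] The geometric monodromy group of $\phi$ is $S_d$.
\item[(b)] There is a simple critical point $\gamma$ such that $\phi^n(\gamma)=\phi^j(c)$, with $c$ critical and $1\leq j\leq n$, only when $(j,c)=(n,\gamma)$.
\item[(c)] The point $\alpha$ is not postcritical, and the diagonal is the only periodic curve through $(\alpha,\alpha)$.
\end{enumerate}
\end{definition}

Conditions (a) and (c) are necessary for finite index. So is (b) for quadratic rational maps and cubic polynomials; see Proposition \ref{necessary}. Condition (c) excludes periodic points, and fixed points of automorphisms of $\phi$.

\begin{definition}
When $\hc(\phi)>0$, we set
\[\rho(K,\phi,\alpha)=\frac{1+g(K)+h(\phi)+h(\alpha)}{\hc(\phi)}.\]
\end{definition}

For $\phi=(x-p)^2+q$ over $k(t)$ and $\alpha=0$, this is comparable to the ratio $\max\{h(p),h(q)\}/h(p-q)$ that governs the bounds of \cite{Hin}.

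Over number fields we use \emph{Vojta's conjecture} in the following form \cite{Voj}. Let $W$ be a smooth projective variety over a number field, $\omega_W$ its canonical class, $\Delta$ a simple normal crossings divisor, and $A$ an ample divisor. Given $\epsilon>0$ and a bound on the degree, all algebraic points $P$ of that bounded degree outside a proper closed subset satisfy
\[h_{\omega_W+\Delta}(P)\leq N^{(1)}(\Delta,P)+\operatorname{d}(P)+\epsilon h_A(P)+O(1).\]
Here $N^{(1)}$ is the truncated counting function and $\operatorname{d}(P)$ is the normalized logarithmic discriminant. A proof has recently been announced \cite{OAI}. We have not checked it, and so we keep the conjecture as a hypothesis.

\begin{theorem}[\emph{Uniform Open Image Theorem}]\label{main}
Fix $d\geq2$ and $\rho\geq1$. Consider the triples $(K,\phi,\alpha)$ in which $\deg\phi=d$, the pair $(\phi,\alpha)$ is admissible, $\hc(\phi)>0$, and $\rho(K,\phi,\alpha)\leq\rho$.
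\begin{enumerate}
\item There is an integer $n_0=n_0(d,\rho)$ such that, whenever $K$ is a function field, every level $n\geq n_0$ is maximal.
\item Assume Vojta's conjecture and fix $D\geq1$. There is an integer $n_0=n_0(d,\rho,D)$ such that, for all but finitely many of the triples with $[K:\mathbb{Q}]\leq D$, every level $n\geq n_0$ is maximal.
\end{enumerate}
In both cases $\big|\Aut(T_\infty):G_\infty(\phi,\alpha)\big|\leq|\Aut(T_{n_0})|$.
\end{theorem}

The closest earlier results concern maps with few critical points. Over function fields, finite index theorems without a uniform bound were proved for eventually stable cubic polynomials by Bridy and Tucker \cite{BT}, and for unicritical polynomials of prime power degree in \cite{BDGHT}. Over number fields, finite index for quadratic rational maps is Jones's conjecture \cite[Conjecture 3.11]{Jon}. The results of \cite{GNT,BT,JKL}, which use the $abc$ or Vojta conjectures, and the uniform result of \cite{Hin2} for quadratic families, all require a stability or maximality hypothesis. Eventual stability, which means that the number of Galois orbits on $\phi^{-n}(\alpha)$ is bounded, is the subject of a separate conjecture of Jones and Levy \cite{JL}. In Theorem \ref{main} it is part of the conclusion.

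There are two main difficulties. The first is to bound the number of Galois orbits, which occupies Steps 2--4. We show that a backward orbit whose degree fails to grow maximally at infinitely many steps generates fields of bounded discriminant, and that this is impossible. The second is to bound, uniformly, the common zeros of two critical orbits. Over function fields we do this in Step 5, by showing that distant points on two orbits satisfy no differential relation unless they satisfy an algebraic one.

\begin{proof}[Proof of Theorem \ref{main}]
We prove the two parts together.

\medskip\noindent\textbf{Step 1. Passing to a limit.}
If the theorem fails, there is a sequence of triples whose $i$th member has a non-maximal level $\geq i$. In the number field case the triples may be taken distinct, so their critical heights $H_i$ tend to infinity, by the theorems of Northcott and Hermite. Recall that $g(K(u))\ll 1+g(K)+h(u)$ for $u$ of bounded degree. Adjoining the critical points therefore changes $\rho$ and $D$ by bounded factors, and it preserves non-maximality. So we assume that the critical points are rational.

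Fix a nonprincipal ultrafilter, and let $(K,\phi,\alpha)$ now denote the ultraproduct. An element of $\bar K$ is a sequence of elements of bounded degree, and a finite extension of $K$ is an ultraproduct of finite extensions. From now on $h$, $\hh$, $g$ and $\wt$ denote limits along the ultrafilter after division by $H_i$. For a sequence $f=(f_i)$ of functions on places, put
\[\int f=\lim_i H_i^{-1}\sum_v f_i(v).\]
Thus $g(K)$, $h(\phi)$ and $h(\alpha)$ are finite, and $\hh=h+O(1)$. Implied constants may depend on the sequence, and on any indicated parameters.

Over number fields, bounded additive errors vanish in the limit. In particular, archimedean estimates become ultrametric, the primes below a fixed bound have weight zero, and wild ramification contributes nothing. We use these facts without further comment.

Conjugating by $x\mapsto1/(x-k_i)$, for suitable integers $k_i$ of height $o(H_i)$, we may assume that $\infty$ is not in the grand orbit of $\alpha$ or of any critical point. Fix a critical point $c$ with $\hh(c)>0$. A backward orbit of a non-periodic point meets each critical point at most once. Local degrees along such orbits are therefore bounded, and
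\begin{equation}\label{count}
\#\phi^{-j}(c)\gg d^j.
\end{equation}
Let $t$ be the cross-ratio of $\phi(c),\phi^2(c),\phi^3(c),\phi^j(c)$, with $j$ so large that $h(t)>0$.

In the number field case, let $L/K$ be finite, and let $F\subset L$ be a finitely generated field whose elements have finite height. If $W$ is a smooth projective model of $F$, the inclusion $F\subset L$ defines a sequence of points that avoids every proper closed subset of $W$. Writing $\lambda_\Delta$ for a local height, Vojta's conjecture gives
\begin{equation}\label{vojta}
h_{\omega_W}+\int(\lambda_\Delta-\pi_v)^+\leq g(L).
\end{equation}
We use this to differentiate. Let $E=\bar K$ in the function field case. In the number field case, let $E\subset\bar K$ be the algebraic closure of the field $F_0$ generated over $\mathbb{Q}$ by $\alpha$, $c$ and the coefficients of $\phi$.

\begin{lemma}\label{derivation}
There is a derivation $u\mapsto u'$ of $E$, with $t'\neq0$, that has the following property. If $L/K$ is finite and $U\subset E\cap L^*$ is a finite set, there is a function $e\geq0$ on the places of $L$ such that
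\[v(u')\geq 2\min(v(u),0)-e(v)\quad\text{and}\quad v(u')\geq v(u)-\pi_v-e(v)\qquad(u\in U).\]
Moreover $\int e\ll1+g(L)$, with a constant independent of $L$ and $U$.
\end{lemma}
\begin{proof}
Over function fields take $d/dt$ and $e(v)=v^+(dt)$.

Over number fields $t$ is transcendental, since $h(t)>0$. Choose a derivation $\partial$ of $F_0$ with $\partial t\neq0$, and extend it to $E$. Fix a smooth projective model $W_0$ of $F_0$. Let $W\to W_0$ be a smooth projective model of $F_0(U)$ on which each $u\in U$ is a morphism to $\PP^1$, with zeros and poles in a simple normal crossings divisor $\Delta$. Let $R$ be the ramification divisor, and let $A$ be the pullback of the polar divisor of $\partial$ on $W_0$.

By Cramer's rule, $\partial$ is a section of $T_W(R+A)$. Hence $u'$ is a section of $u^*T_{\PP^1}(R+A)$, and $u'/u$ is a section of $\mathcal{O}(R+A+\Delta)$. So we may take $e=\lambda_R+\lambda_A+(\lambda_\Delta-\pi_v)^+$. Since $h_{\omega_W}=h_{\omega_{W_0}}+\int\lambda_R$, the bound on $\int e$ follows from (\ref{vojta}).
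\end{proof}

\begin{remark}
A different link between $abc$ and arithmetic derivatives was found by Pasten \cite{Pas}.
\end{remark}

\begin{lemma}\label{dense}
For every $r\geq0$, the jets $(a,a',\dots,a^{(r)})$ of the points of any infinite forward or backward orbit in $E$ are Zariski dense in $\mathbb{A}^{r+1}$.
\end{lemma}
\begin{proof}
Extend the derivation to a derivation $\mathcal D$ of $E(X_0,X_1,\dots)$ by $\mathcal DX_j=X_{j+1}$. A rational function $F$ acts on jets by $\tilde F^*X_j=\mathcal D^jF(X_0)$. If $F_X$ denotes its usual derivative, then for $r\geq1$
\begin{equation}\label{jet}
\mathcal D^rF(X_0)=F_X(X_0)X_r+Q_r,\qquad Q_r\in E(X_0)[X_1,\dots,X_{r-1}].
\end{equation}
Call an irreducible hypersurface \emph{horizontal} if it dominates the $X_0$-line. Suppose $r$ is least such that the jets are not dense. Then $r\geq1$, and the components of their closure that dominate $\mathbb{A}^r$ are horizontal hypersurfaces, which $\tilde\phi$ maps to one another. So it suffices to show that no horizontal hypersurface is periodic.

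Suppose that one is fixed by $\tilde F$, where $F$ is an iterate of $\phi$ and $r$ is as small as possible. Its equation then involves $X_r$. Let $\xi\in E(X_0,\dots,X_{r-1})$ be the mean of the roots in $X_r$. By (\ref{jet}), the roots over a general point are carried by an affine bijection to the roots over its image. Thus
\begin{equation}\label{mean}
\tilde F^*\xi=F_X\,\xi+Q_r,
\end{equation}
and the same holds for each iterate of $F$. The image of a horizontal pole of $\xi$ is again one. By the minimality of $r$, the poles of $\xi$ therefore lie over finitely many values of $X_0$.

If $r\geq2$, differentiate (\ref{mean}) with respect to $X_{r-1}$. With $\eta=\partial\xi/\partial X_{r-1}$ we get
\[r\,\mathcal D(F_X)/F_X=\tilde F^*\eta-\eta.\]
The forward and backward orbits of $c$ are infinite. So, after replacing $F$ by an iterate, it has a critical point $\zeta$ such that $\eta$ is regular over both $\zeta$ and $F(\zeta)$. The left side has a pole along $X_0=\zeta$ and the right side does not, a contradiction.

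If $r=1$, then (\ref{mean}) says that the extension $\partial$ of our derivation to $E(X_0)$ given by $\partial X_0=\xi$ commutes with $F^*$. For $p\in\PP^1(E)$, let $u_p$ be a local parameter and $o(p)\geq0$ the order of the pole of $\partial u_p$ at $p$. If $F$ has local degree $e_p$ at $p$, then $o(p)\geq e_p\,o(F(p))$. Summing over $p$ shows that $o=0$. It follows that $\partial u_b$ vanishes at $b$ whenever $b$ is a critical value of an iterate of $F$, that is, whenever $b$ is postcritical. Choose a coordinate $X$ placing three such points at $0,1,\infty$. Then $\partial X$ is a polynomial of degree at most one vanishing at $0$ and $1$, so it is zero. In this coordinate every postcritical point has derivative zero, which contradicts $t'\neq0$.
\end{proof}

\noindent\textbf{Step 2. Small points have large discriminants.}
We need three standard tools.

\emph{A basis.} Let $\Phi$ be a homogeneous lift of $\phi$, and put $\kappa_v=\log^+(\|\Phi\|_v^{2d}/|\operatorname{Res}\Phi|_v)$, so that $\int\kappa=2d\,h(\phi)$. Since $\|\Phi(P)\|_v\geq e^{-\kappa_v}\|\Phi\|_v\|P\|_v^d$, the map $\Phi$ multiplies a relative error $\|P-P_1\|_v/\|P\|_v\leq1$ by at most $e^{\kappa_v}$. Write $\Phi^i(X,1)=(A_i,B_i)$. Given $M$, let $\mathbf p(X)$ be the vector of the products
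\[\prod_{0\leq i<M}A_i^{e_i}B_i^{d-1-e_i},\qquad 0\leq e_i<d.\]
They form a basis of the polynomials of degree less than $d^M$. For finite $b$,
\begin{equation}\label{basis}
h(\mathbf p(b))=(d-1)\sum_{i<M}h(\phi^i(b))\leq d^M\hh(b)+O(M).
\end{equation}
Also $\|\mathbf p\|_v\leq\|\mathbf p(b)\|_v$ on the disc of radius $e^{-M\kappa_v}$ about $b$. Hence the $\nu$th Taylor coefficient of $\mathbf p$ at $b$ has norm at most $e^{\nu M\kappa_v}\|\mathbf p(b)\|_v$.

\emph{Siegel's lemma} \cite{BV,Thu}. Suppose that $r<n$ linear forms in $n$ variables have heights summing to $T$, and that their span is defined over $L$. Then they have a common zero in $L^n\setminus\{0\}$ of height at most $T/(n-r)+O(g(L))$.

\emph{A positive form.} Let $\lambda_v(a,b)$ be minus the logarithm of the chordal distance. The normalized Arakelov--Green function of $\phi$ is
\[\lambda_v(a,b)+G_v(a)+G_v(b)+\kappa_v/(d^2-d),\]
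where $G_v=O(\kappa_v)$ is the normalized escape rate. Its sum over $v$ is $\hh(a)+\hh(b)$, and it is a positive semidefinite kernel on the non-classical points of the Berkovich line \cite{BR,FRL}. (At an archimedean place we apply this to the non-archimedean absolute value $\lim|u_i|^{1/H_i}$.) By the estimate for relative errors, $G_v$ varies by $O(d^{-k}\kappa_v)$ on a ball of radius $e^{-k\kappa_v}$. Given a function $R\geq k\kappa$, evaluate the kernel at balls of radius $e^{-R(v)}$ and sum over $v$. We obtain a positive semidefinite form on formal combinations of points, with
\begin{equation}\label{form}
\begin{aligned}
\langle a,b\rangle&=\hh(a)+\hh(b)-\textstyle\int(\lambda(a,b)-R)^++O(d^{-k})\qquad(a\neq b),\\
\langle a,a\rangle&\leq\textstyle\int R+O(1).
\end{aligned}
\end{equation}

\begin{lemma}\label{lang}
Let $a_1,a_2,\ldots\in E$ be distinct points forming a forward or backward orbit, with $\hh(a_j)\to0$. Then $g(K(a_j))$ is unbounded.
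\end{lemma}
\begin{proof}
Suppose it is bounded. Fix $n$, and put
\[F=\phi^n,\qquad\Gamma=\bigcup_{0\leq j<n}\phi^{-j}(c),\qquad\Lambda=\sum_{\zeta\in\Gamma}\hh(\zeta).\]
The points of $\Gamma$ are critical for $F$, and $\Lambda\gg n$ by (\ref{count}).

Take $M$ large and $\mu=M^2$. We seek a combination $\Psi(X,Y)$ of the entries of $\mathbf p(X)Y^k$, for $0\leq k\leq\mu$, that vanishes to order $\mu$ at each point $(\zeta,F(\zeta)')$. There are $(\mu+1)d^M$ unknowns. Each $\zeta$ imposes $\mu(\mu+1)/2$ conditions, of height at most $d^M\hh(\zeta)+O_n(\mu M)$. Siegel's lemma gives $\Psi\neq0$ whose coefficients in this basis have height
\[h(\Psi)\leq\mu\Lambda/2+O_n(1).\]

By Lemma \ref{dense}, $\Psi_j=\Psi(a_j,F(a_j)')$ is nonzero for infinitely many $j$. Let $\dot F$ be the result of differentiating $F$ with its variable held constant. Then
\[F(a_j)'-F(\zeta)'=F_X(a_j)\,a_j'+\dot F(a_j)-\dot F(\zeta),\]
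and both $F_X$ and $\dot F-\dot F(\zeta)$ vanish at $\zeta$. Expand $\Psi$ about $(\zeta,F(\zeta)')$. We find a function $R$, independent of $j$ and with $\int R<\infty$, such that
\[\log\frac{\|\Psi\|_v\,\|\mathbf p(a_j)\|_v\,\max(1,|a_j'|_v,|F(a_j)'|_v)^\mu}{|\Psi_j|_v}\geq\mu\sum_{\zeta\in\Gamma}\big(\lambda_v(a_j,\zeta)-R(v)\big)^+.\]
Indeed, the left side is never negative, and for $R$ large enough at most one term on the right is positive. Lemma \ref{derivation} gives $h(1:a_j':F(a_j)')\ll1$ for large $j$, with a constant independent of $n$. Summing over $v$ and using (\ref{basis}), we get, for infinitely many $j$,
\begin{equation}\label{upper}
\sum_{\zeta\in\Gamma}\int(\lambda(a_j,\zeta)-R)^+\leq\Lambda/2+O(1)+O_n(1/M).
\end{equation}

On the other hand, for each $\zeta$ and $\epsilon>0$, the corresponding integral is at least $\hh(\zeta)-\epsilon$ for all large $j$. If not, replace $R$ by $R+k\kappa$, and let $A$ be the mean of very many offending $a_j$ with $j$ large. By (\ref{form}),
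\[\langle A,\zeta\rangle\geq\epsilon-O(d^{-k}),\qquad\langle A,A\rangle\ll d^{-k},\qquad\langle\zeta,\zeta\rangle\ll_R k.\]
For large $k$ this violates the Cauchy--Schwarz inequality. Taking $M$ large in (\ref{upper}) now gives $\Lambda\ll1$, which is false for large $n$.
\end{proof}

The orbit of $\gamma$ is infinite by (b), so Lemma \ref{lang} shows that $\hh(\gamma)>0$.

\begin{remark}
Lemma \ref{lang} is a form of the dynamical Lang conjecture. For polynomials, Looper \cite{Loo} deduced that conjecture from a generalization of $abc$.
\end{remark}

\noindent\textbf{Step 3. Collisions and inertia.}
Let $Z_m$ be the curve of pairs $(\xi,\eta)$ with $\phi^m(\xi)=\phi^m(\eta)$ and $\phi^{m-1}(\xi)\neq\phi^{m-1}(\eta)$. Put $q=d^m$. The function $\beta=\phi^m(\xi)$ has degree $\Delta_m=q(q-q/d)$ on $Z_m$. This curve is geometrically irreducible, because the monodromy group of $\phi^m$ is $\Aut(T_m)$. Indeed, as in \cite{JKMT}, condition (b) provides a transposition of siblings at each level, and (a) makes all such transpositions conjugate.

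Let $b$ be a critical value of $\phi$. Near $\zeta\in\phi^{-m}(b)$, write
\[\phi^m(\zeta+u)-b=a\,u^e\prod_k(1-u/u_k)^{n_k}.\]
At a place of residue characteristic $0$ or greater than $q$, the series $u\prod_k(1-u/u_k)^{n_k/e}$ is an automorphism of the open disc of radius $\min_k(1,|u_k|_v)$. At the remaining places one loses a bounded factor. So the equation $\phi^m(\xi)=b+T$ has $q$ Puiseux series solutions, whose coefficients of $T^\nu$ are bounded by $e^{(1+\nu)R_m(v)}$, with $\int R_m\leq C^m$. Here and below $C$ is a constant that may grow from line to line.

Likewise, there is a set $S_m$ of places of $K$, of weight at most $C^m$, outside which the following hold: $v$ is finite with residue characteristic $0$ or greater than $2q$, the map $\phi$ has good reduction, $R_m(v)=0$, the points $b$ and $\zeta$ are integral, and the $\zeta$ have distinct reductions.

The $\Delta_m$ branches of $Z_m$ over $b$ are pairs of these series. Call a branch \emph{diagonal} if its two constant terms agree, and let $\sigma$ be the proportion of diagonal branches. If $\hh(b)>0$, then the local degrees over $b$ are bounded, so $\sigma\ll d^{-m}$. If $m=1$ and $b=\phi(\gamma)$, then $\sigma=2/\Delta_1$.

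For $P=(\xi,\eta)\in Z_m$, let $I^=(P)$ be the integral of $v^+(\beta-b)$ over the places of $K(P)$, not above $S_m$, at which $\xi\equiv\eta$. Let $I^{\neq}(P)$ be the integral over the other places not above $S_m$. In the next two lemmas the levels are allowed to be unbounded in $i$.

\begin{lemma}\label{collision}
If $\beta=\phi^m(\xi)$ is a vertex of $T_\infty$ of degree at least $N$ over $K$, then
\[I^=(P)\leq\sigma\hh(b)+C^mN^{-1/5}\qquad\text{and}\qquad I^{\neq}(P)\leq(1-\sigma)\hh(b)+C^mN^{-1/5}.\]
\end{lemma}
\begin{proof}
Both integrals are $O(1)$, so we may assume that $N^{1/m}$ is large. Choose integers with $d^M\asymp N^{1/2}$ and $\mu\asymp N^{1/4}$. Let $\Theta$ be the vector of the functions $\xi^j\eta^k\mathbf p(\beta)$, with $0\leq j<q$ and $0\leq k<q-q/d$. Its $\Delta_md^M$ entries are linearly independent on $Z_m$.

We seek a combination $\Psi$ of them that is $O(T^\mu)$ on every diagonal branch. A cycle of $e$ conjugate branches imposes $e\mu$ conditions. So there are $\sigma\Delta_m\mu$ conditions, their span is defined over $K$, and each has height at most $d^M\hh(b)+O(\mu(M+C^m))$. Siegel's lemma gives $\Psi\neq0$ over $K$ with
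\[h(\Psi)\leq\mu\big(\sigma\hh(b)+C^mN^{-1/5}\big).\]
The function $\Psi$ has at most $C^md^M<N$ zeros, while $P$ has at least $N$ conjugates. Hence $\Psi(P)\neq0$.

The quantity $\log(\|\Psi\|_v\|\Theta(P)\|_v/|\Psi(P)|_v)$ is never negative. At a place contributing to $I^=(P)$, the point $P$ is the value of a diagonal branch at $T=\beta-b$, and $\|\Theta(P)\|_v=\|\mathbf p(b)\|_v$. So there the quantity is at least $\mu\,v(\beta-b)$. Summing over $v$,
\[\mu I^=(P)\leq h(\Psi)+h(\Theta(P)).\]
Since $\hh(\beta)\leq\hh(\alpha)/N$, (\ref{basis}) gives $h(\Theta(P))\ll q+M$. This proves the first inequality. For the second, use the branches that are not diagonal.
\end{proof}

\begin{lemma}\label{inertia}
For each $s\geq1$ there are $\epsilon>0$ and $l_0$ with the following property. Let $\beta$ be a vertex, $L=K(\beta)$, and $l\geq l_0$. Suppose that $\phi^{-(l-1)}(\beta)$ has at most $s$ Galois orbits over $L$. Let $\Pi$ be a set of simple zeros of $\phi^l(\gamma)-\beta$ in $L$, with $d^{-l}\wt(\Pi)\geq(1-\epsilon)\hh(\gamma)$. Then any two siblings in $\phi^{-l}(\beta)$ are interchanged by an inertia element at some place of $\Pi$.
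\end{lemma}
\begin{proof}
Take $m=1$ and $b=\phi(\gamma)$. Remove from $\Pi$ the places above $S_1$ and the poles of $\beta$, which have weight $O(1)$. Along a path from $\beta$ to a point of $\phi^{-(l-1)}(\beta)$, the degree fails to be multiplied by $d$ at most $s-1$ times. So each orbit $O$ has at least $d^{l-s}$ elements.

At $v\in\Pi$, the series $\phi^{l-1}(b+T)-\beta$ is integral, has nonzero reduction, and has a uniformizer as constant term. By Weierstrass preparation it has an Eisenstein factor. So for some orbit $O$, with representative $\zeta$, there is a place of $K(\zeta)$ of residue degree one over $v$ at which $\zeta-b$ is a uniformizer. Assign $v$ to $O$, and let $w_O$ be the total weight assigned to $O$. If $P$ is a pair of children of $\zeta$, then
\[w_O/|O|\leq I^=(P)+I^{\neq}(P).\]
If the two children are congruent above one of the assigned places, they are the values at $T=\zeta-b$ of the two branches $\gamma\pm\sqrt{T/a}+\cdots$, and inertia interchanges them. Thus if the conclusion fails for some pair $P$, its orbit satisfies $w_O/|O|\leq I^{\neq}(P)$.

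Apply Lemma \ref{collision} with $N=d^{l_0-s}$ and sum over the orbits. We obtain
\[(1-\epsilon)\hh(b)\leq\big(1-2d^{1-s}/\Delta_1\big)\hh(b)+O(N^{-1/5}).\]
This is false when $\epsilon$ is small and $l_0$ is large.
\end{proof}

\begin{lemma}\label{simple}
For each $\epsilon>0$ there is $C_\epsilon$ with the following property. Let $\beta$ be a vertex, $L=K(\beta)$, and $d^l\geq C_\epsilon(1+g(L))$. Then the simple zeros of $\phi^l(\gamma)-\beta$ in $L$ have weight at least $(1-\epsilon)d^l\hh(\gamma)$.
\end{lemma}
\begin{proof}
Fix $m$, and put $q=d^m$, $z=\phi^{l-m}(\gamma)$ and $G=1+g(L)$. We work over the field generated by $\phi^{-m}(\beta)=\{a_1,\dots,a_q\}$, for which $g=O_m(G)$. There is a nonzero polynomial $\Psi(X,Y)$ of degree at most $2\sqrt q$ that vanishes at every $(a_j,a_j')$. By Lemma \ref{derivation} and Cramer's rule, its coefficients may be taken of height $O_m(G)$.

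We claim that $\Psi(z,z')\neq0$ if $C_\epsilon$ is large. By Lemma \ref{dense} there is $k$, with $1\leq k\ll_m1$, such that $b=\phi^k(\gamma)$ satisfies $\Psi(b,b')\neq0$. Write $F=\phi^k$ and $z=F(w)$, where $w=\phi^{l-m-k}(\gamma)$. Then
\[z'-b'=F_X(w)w'+\dot F(w)-\dot F(\gamma).\]
So at the zeros of $w-\gamma$, the valuations of $z-b$, of $z'-b'$, and hence of $\Psi(z,z')-\Psi(b,b')$ are at least $v(w-\gamma)$, up to an error of integral $O_m(G)$. If $\Psi(z,z')=0$, this forces $h(w)\ll_mG$. That proves the claim.

Where $v(z-a_j)>0$, Lemma \ref{derivation} gives $v(\Psi(z,z'))\geq v(z-a_j)-\pi_v$, up to an error of the same size. Therefore
\begin{equation}\label{excess}
\sum_j\int(v(z-a_j)-\pi_v)^+\leq h(\Psi(z,z'))+O_m(G)\leq6\sqrt q\,h(z)+O_m(G).
\end{equation}
Put $x=\phi^l(\gamma)$. It follows that, over $L$,
\[\int(v(x-\beta)-\pi_v)^+\leq6q^{-1/2}d^l\hh(\gamma)+O_m(G).\]
Since $\int v^+(x-\beta)=d^l\hh(\gamma)+O(1)$, it remains to choose $m$ large and then $C_\epsilon$ large.
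\end{proof}

\noindent\textbf{Step 4. The number of orbits is bounded.}
We claim that the number of Galois orbits on $\phi^{-n}(\alpha)$ over the ultraproduct $K$ is bounded as $n$ runs through the integers. If not, there is a backward orbit $\beta_0=\alpha,\beta_1,\dots$ whose degrees $N_j$ satisfy $N_j<dN_{j-1}$ for infinitely many $j$. Call these indices \emph{drops}. The $\beta_j$ are distinct, because $\alpha$ is not periodic.

Let $r_j$ be the weight of the places of $K(\beta_{j-1})$, of good reduction for $\phi$, that ramify in $K(\beta_j)$. At such a place $\beta_{j-1}$ is congruent to a critical value, so $r_j\ll1$. Also $r_j=0$ unless $N_j\geq2N_{j-1}$. By tameness, the places of bad reduction contribute $O(1)$ to the discriminant of the whole tower. Thus
\begin{equation}\label{genus}
g(K(\beta_j))\ll1+r_1+\dots+r_j\ll\log(2N_j).
\end{equation}

Now use Lemma \ref{simple}, and Lemma \ref{inertia} with $s=1$. If $d^l\geq C\log(2N_j)$ and $\phi^{-(l-1)}(\beta_j)$ is a single orbit over $K(\beta_j)$, then so is $\phi^{-l}(\beta_j)$, and by induction so are all deeper levels. That would leave no further drops. Hence \emph{each index $j$ is followed by a drop within $O(\log\log(3N_j))$ steps.}

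We use this to improve the bound on $r_j$. Let $m\geq1$, $N=N_{j-1}$ and $p=N_{j+m-1}/N_j$. We claim that
\begin{equation}\label{rj}
r_j\ll p\,d^{-m}+C^mN^{-1/5}.
\end{equation}
It suffices to treat the ramified places at which $\beta_{j-1}\equiv b$, for one critical value $b$.

Consider first those not above $S_m$. There are at most $(dp)^2$ pairs $P\in Z_m$ of conjugates of $\beta_{j+m-1}$ over $K(\beta_{j-1})$. At a ramified place, some inertia element $\tau$ moves a conjugate of $\beta_j$. It then gives $p$ congruent pairs $(\xi,\tau\xi)$ among them. So the weight of these places is at most $p^{-1}\sum_PI^=(P)$, and Lemma \ref{collision} bounds this as required.

For $v\in S_m$ of good reduction, let $n_v$ be the number of places of $K(\beta_{j-1})$ above $v$, counted with residue degree, at which $\beta_{j-1}\equiv b$. Apply (\ref{form}) to the sum of the $N$ conjugates of $\beta_{j-1}$, with $k=\lceil\log_d(2N)\rceil$ and $R=k\kappa$. Since $\hh(\beta_{j-1})\ll1/N$, positivity gives
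\[\int n_v(n_v-1)\pi_v\ll N\log(2N).\]
By Cauchy--Schwarz, the weight $N^{-1}\int n_v\pi_v$ of these places is at most $C^mN^{-1/5}$. This proves (\ref{rj}).

Suppose that $N$ is large, and take $m=\lfloor\epsilon\log N\rfloor$ for a small fixed $\epsilon$. The last term of (\ref{rj}) is then at most $N^{-1/10}$. Between $j$ and $j+m-1$ the degrees are at most $N^2$, so there are $\gg m/\log m$ drops. Each multiplies $p\,d^{-m}$ by at most $1-1/d$. Hence $r_j\ll(\log 2N_{j-1})^{-2}$, a bound that is trivial when $N$ is bounded.

The degree at least doubles whenever $r_j\neq0$, so $\sum_jr_j$ converges. By (\ref{genus}), $g(K(\beta_j))$ is bounded. This contradicts Lemma \ref{lang}, and the claim follows.

\medskip\noindent\textbf{Step 5. Zeros of critical orbits.}
Let $s$ be the bound from Step 4. For the $i$th triple, let $n_i$ be the least level that either has more than $s$ orbits, or is non-maximal and at least $i$. Then $n=(n_i)$ tends to infinity along the ultrafilter. Level $n-1$ has at most $s$ orbits, and level $n$ is not maximal.

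We now change scale, replacing $H_i$ by $d^{n_i}H_i$. The elements of $\bar K$ of height zero form an algebraically closed field $\cS$, over which $\phi$, $\alpha$ and $t$ are defined. In the function field case $\cS$ is closed under differentiation. We freely adjoin finitely many elements of $\cS$ to $K$, since the resulting extensions have $g=0$ and are ramified in weight zero. We also ignore functions on places whose absolute value has integral zero.

Call $x$ \emph{divisible} if $h(x)>0$ and $x=\phi^{n-j}(c_1)$ for some integer $j\geq0$ and critical point $c_1$. Then $x_m=\phi^{n-j-m}(c_1)$ is also divisible, with $\phi^m(x_m)=x$ and $h(x_m)=d^{-m}h(x)$.

\begin{lemma}\label{degrees}
Let $\mathcal F/\cS$ be a finitely generated field whose elements have finite height. Let $u_1,\dots,u_k$ be a transcendence basis, and let $z\in\mathcal F$. Put $\delta=[\mathcal F:\cS(u_1,\dots,u_k)]$. Let $\delta_j$ be the corresponding degree when $u_j$ is replaced by $z$, or $0$ if that degree is infinite. Then
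\[\delta\,h(z)\leq\Big(\sum_j\delta_j\Big)\Big(\sum_jh(u_j)\Big).\]
\end{lemma}
\begin{proof}
We use the linear algebra that proves quasi-equivalence of heights; compare \cite{Hab}. We may assume that $z\notin\cS$. Let $P(u,z)$ be the irreducible relation, of degree $e$ in $z$ and $e_j$ in $u_j$, so that $e_j/e=\delta_j/\delta$. Modulo $P$, the polynomials of degree less than $N$ in each $u_j$ and less than $M+e$ in $z$ span a space of dimension at most $eN^k+MN^{k-1}\sum e_j$.

So if $M\sum e_j<eN$, there is a nontrivial relation $z^MA(u,z)=B(u,z)$, with $A$ and $B$ of degree less than $N$ in each $u_j$ and less than $e$ in $z$. These degrees force $A(u,z)\neq0$. Thus $Mh(z)\leq N\sum h(u_j)+e\,h(z)$. Take $M$ as large as possible and let $N\to\infty$.
\end{proof}

\begin{lemma}\label{independent}
In the function field case, a divisible element $x$ and its derivatives are algebraically independent over $\cS$. If two divisible elements $x,y$ are algebraically independent over $\cS$, then so is the family of all $x^{(j)}$ and $y^{(j)}$.
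\end{lemma}
\begin{proof}
Throughout, $m$ is large, $F=\phi^m$, $z=x_m$ and $w=y_m$. Lemma \ref{derivation} gives $h(z^{(j)})\leq2^jh(z)$, and similarly for $w$.

\emph{One element.} Suppose that $P(x,\dots,x^{(r)})=0$ is an irreducible relation of least order, so that $r\geq1$. The degree of $z^{(r)}$ over $\cS(z,\dots,z^{(r-1)})$ does not increase with $m$. Replacing $x$ by some $x_m$, we may assume that it is constant. Then $P$, as a polynomial in its last variable $X_r$, stays irreducible over that field.

Let $\Omega$ be the product of $P$ with its leading coefficient and its discriminant in $X_r$. By Lemma \ref{dense}, there is $l\geq1$ such that $\Omega$ does not vanish at the jet of $\phi^l(c)$. Let $\zeta\in\phi^{-(m-l)}(c)$, so that $F_X(\zeta)=0$. Put $L=\cS(z',\dots,z^{(r-1)})$, and write
\[x^{(r)}=F_X(z)z^{(r)}+Q\]
as in (\ref{jet}). The element $\Omega(x,\dots,x^{(r-1)},Q)$ of $L(z)$ is nonzero at $z=\zeta$, as one sees by specializing each $z^{(j)}$ to $\zeta^{(j)}$. Hensel's lemma now embeds $\mathcal F=L(z,z^{(r)})$ in $\bar L((z-\zeta))$ so that $x^{(r)}-Q$ is a unit. Hence $z^{(r)}$ has a pole above $z=\zeta$.

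By (\ref{count}) there are $\gg d^m$ choices of $\zeta$. So in Lemma \ref{degrees}, with $u=(z',\dots,z^{(r)})$, we have $\delta\gg d^m$. The relation has bounded degree in each $z^{(j)}$ with $j\geq1$, so $\delta_j\ll1$. We get $h(z)\ll d^{-m}h(z)$, which is absurd.

\emph{Two elements.} Suppose that there is a relation. Take an irreducible one,
\[P(x,\dots,x^{(r)},y,\dots,y^{(k)})=0,\]
with $(r,k)$ minimal in the product order. By the first case, it involves both $X_r$ and $Y_k$. By symmetry we may assume that $r\geq1$. As before, we may assume that $P$ stays irreducible in $X_r$ after the lower jets of $z$ and $w$ are adjoined. Put
\[L_0=\cS(z',\dots,z^{(r-1)},w',\dots,w^{(k)}),\qquad L=L_0(z^{(r+1)}),\qquad\mathcal F=L(z,w,z^{(r)}).\]
Differentiating the relation gives
\begin{equation}\label{top}
w^{(k+1)}=-\frac{P_{X_r}\,F_X(z)}{P_{Y_k}\,F_X(w)}\,z^{(r+1)}+\psi,\qquad\psi\in L_0(z,w,z^{(r)}).
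\end{equation}
Here $z^{(r+1)}$ is transcendental over $L_0(z,w,z^{(r)})$. Otherwise the algebraic closure of that field would be closed under differentiation, contrary to the first case.

Define $\Omega$ as before, but multiplied also by the resultant of $P$ and $P_{Y_k}$ in $X_r$. By Lemma \ref{dense}, it does not vanish at the jets of some pair $(\phi^{l_1}(c),\phi^{l_2}(c))$ with $l_1,l_2\geq1$. Let $\zeta_j\in\phi^{-(m-l_j)}(c)$. The same specialization and Hensel's lemma give a root $x^{(r)}\in\bar L_0[[z-\zeta_1,w-\zeta_2]]$ for which $x^{(r)}-Q$, $P_{X_r}$ and $P_{Y_k}$ are units. This embeds $\mathcal F$ in $\bar L((z-\zeta_1))((w-\zeta_2))$.

Consider the resulting valuation of rank two: first the order in $w-\zeta_2$, then the order in $z-\zeta_1$. The value of $z^{(r)}$ is $(0,-a)$ with $a>0$. The value of $w^{(k+1)}$ has negative first entry. Indeed, the coefficient of $z^{(r+1)}$ in (\ref{top}) has a pole along $w=\zeta_2$, and $\psi$ cannot cancel it because $z^{(r+1)}$ is transcendental over $\bar L_0$.

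It follows that $z^{(r)}$ and $w^{(k+1)}$ are algebraically independent over $L$. It also follows that the valuation ring induced on $L(z^{(r)},w^{(k+1)})$ is that of the lexicographic degree, whatever $(\zeta_1,\zeta_2)$ is. This ring thus has $\gg d^{2m}$ extensions to $\mathcal F$. So with
\[u=(z',\dots,z^{(r+1)},w',\dots,w^{(k+1)})\]
in Lemma \ref{degrees}, we have $\delta\gg d^{2m}$.

To bound $\delta_j$, fix $z$ and all entries of $u$ except $u_j$. The relation and its derivative give two equations for $(w,u_j)$, of degree $O(d^m)$ in $w$ and $O(1)$ in $u_j$. Their Jacobian with respect to $(w^{(k)},w^{(k+1)})$ is nonzero in $\mathcal F$, so they define our variety near its generic point. Hence $\delta_j$ is at most the number of isolated solutions, which is $O(d^m)$ by B\'ezout's theorem.

Lemma \ref{degrees} now gives $h(z)\ll d^{-m}(h(z)+h(w))$. This is absurd, since $h(w)/h(z)$ does not depend on $m$.
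\end{proof}

For $a\in\cS$, put $\theta(a)=1-\lim_m d^{-m}\#\phi^{-m}(a)$. Let $\ell(a)$ be the least $l\geq1$ such that $a$ is the $l$th image of a critical point, or $\infty$ if there is none. Counting the preimages lost at each level gives
\[d^{-\ell(a)}\leq\theta(a)\leq2d\cdot d^{-\ell(a)}.\]

\begin{lemma}\label{zeros}
Let $x$ and $y$ be divisible.
\begin{enumerate}
\item For $a\in\cS$ we have $\int(v(x-a)-\pi_v)^+=\theta(a)h(x)$.
\item If $x$ and $y$ are algebraically independent over $\cS$, the common zeros of $x-\alpha$ and $y-\alpha$ have weight zero.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $z=x_m$ and $w=y_m$.

(1) After a constant change of coordinate, the distinct points $a_j$ of $\phi^{-m}(a)$ are finite. We have
\[\sum_j\int(v(z-a_j)-\pi_v)^+\leq6d^{m/2}h(z).\]
Over function fields this is proved as (\ref{excess}) was. The error terms are now zero, and $\Psi(z,z')\neq0$ by Lemma \ref{independent}. Over number fields, spread out $\PP^1$ and the divisor $\sum_j(a_j)$ over a finitely generated subfield of $\cS$, and apply (\ref{vojta}). Vertical divisors have height zero, so the sum is at most $2h(z)$.

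Thus the zeros of $x-a$ have weight $(\#\phi^{-m}(a)+O(d^{m/2}))\,h(z)$. Let $m\to\infty$.

(2) At a common zero, $(z,w)$ reduces to one of the $d^{2m}$ points $(a,b)$ of $\phi^{-m}(\alpha)\times\phi^{-m}(\alpha)$. Over number fields we follow Huang \cite{Hua}, and apply (\ref{vojta}) to the blow-up of $\PP^1\times\PP^1$ at these points. The weight is at most $2h(z)+2h(w)$, which tends to zero.

Over function fields, fix $k\geq1$. For one of these points, put $U=z-a$, $V=w-b$ and $\partial_U=(1/U')\,d/dt$. At a common zero where $U$ and $t-t(v)$ are uniformizers, Taylor's formula gives
\begin{equation}\label{taylor}
V\equiv-\sum_{j=1}^k\frac{(-U)^j}{j!}\,\partial_U^jV\pmod{U^{k+1}}.
\end{equation}
By (1), the other common zeros have weight zero. Each $\partial_U^jV$ is a polynomial over $\cS$ in $1/U'$ and the $2k$ derivatives $z',\dots,z^{(k)},w',\dots,w^{(k)}$.

We seek a polynomial $\Psi$ over $\cS$ of degree less than $B$ in each of $z$ and $w$, and less than $A$ in each of these derivatives. For every $(a,b)$, we require that it vanish identically modulo $U^{k+1}$ after the substitution (\ref{taylor}). Clearing a power of $U'$, this is at most $d^{2m}(k+1)(A+O_k(1))^{2k}$ conditions on $B^2A^{2k}$ unknowns. So there is a solution $\Psi\neq0$ with $A=O_k(1)$ and $B=\lceil\sqrt{2k+2}\,\rceil d^m$.

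Its value is nonzero by Lemma \ref{independent}, and has height at most $(B+O_k(1))(h(z)+h(w))$. Outside a set of weight zero, it vanishes to order at least $k+1$ at every common zero. Letting $m\to\infty$, the weight of the common zeros is $\ll k^{-1/2}(h(x)+h(y))$. Finally let $k\to\infty$.
\end{proof}

\begin{remark}
Part (1) is close to Yamanoi's second main theorem for small functions \cite{Yam}. The gain from jets of high order in part (2) was suggested by Demailly's construction of jet differentials \cite{Dem}.
\end{remark}

\begin{lemma}\label{periodic}
If two divisible elements $x,y$ are algebraically dependent over $\cS$, then $(x,y)$ lies on a periodic curve defined over $\cS$.
\end{lemma}
\begin{proof}
Let $\Gamma$ be the curve with generic point $(x,y)$. The map $\phi\times\mathrm{id}$ takes periodic curves to periodic curves. So we may replace $x$ by some $x_m$, and assume that $\delta=[\cS(x_m,y):\cS(x_m)]$ does not depend on $m$.

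For a point $p$ of the normalization of $\Gamma$, let $\lambda_p$ be the local height of $(x,y)$ at $p$, and put $\tau(p)=\int(\lambda_p-\pi_v)^+$. For all but finitely many $a$ and $b$, Lemma \ref{zeros} gives
\begin{equation}\label{sums}
\sum_{x(p)=a}\tau(p)=\theta(a)h(x),\qquad\sum_{y(p)=b}\tau(p)=\theta(b)h(y).
\end{equation}

Suppose that $x$ is unramified at $p$ and that $l=\ell(x(p))$ is finite. Since $\delta$ is constant, the curve with function field $\cS(x_l,y)$ normalizes the whole fibre product of $\Gamma$ with $\phi^l$. It therefore has a point $p_1$ that is ramified over $p$. On a curve, heights are proportional to degrees, by Lemma \ref{degrees}. Hence
\[\tau(p)\geq\int(2\lambda_{p_1}-\pi_v)^+\geq\int\lambda_{p_1}=\frac{h(x)}{\delta d^l}.\]
Together with (\ref{sums}), this shows that $\tau(p)\asymp d^{-\ell(x(p))}$ for all but finitely many $p$.

Now take $b=\phi^j(c)$ in (\ref{sums}), noting that $\ell(b)=j+O(1)$. For every large $j$, we find a point
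\[\big(\phi^{j+e_j}(c_j),\ \phi^j(c)\big)\in\Gamma,\]
with $c_j$ critical and $e_j$ bounded. The labels $(c_j,e_j)$ lie in a finite set. So for some $k\geq1$, the labels of $j$ and $j+k$ agree for infinitely many $j$. Then $(\phi\times\phi)^k$ maps infinitely many points of $\Gamma$ into $\Gamma$, and $\Gamma$ is periodic.
\end{proof}

\noindent\textbf{Step 6. Conclusion.}
Let $x=\phi^n(\gamma)$, which is divisible by Step 2. Since $\theta(\alpha)=0$, Lemma \ref{zeros} shows that the simple zeros of $x-\alpha$ have weight $h(x)$.

Let $y=\phi^{n-j}(c_1)$, where $j\geq0$ is fixed, $c_1$ is critical, and $(j,c_1)\neq(0,\gamma)$. We claim that the common zeros of $x-\alpha$ and $y-\alpha$ have weight zero. This is clear if $h(y)=0$, since $y\neq\alpha$. It follows from Lemma \ref{zeros} if $x$ and $y$ are independent over $\cS$. In the remaining case $(x,y)$ lies on a periodic curve $P(X,Y)=0$, by Lemma \ref{periodic}. This curve is not the diagonal, by (b). So $P(\alpha,\alpha)\neq0$, by (c) applied to almost all members of the sequence. But $P(\alpha,\alpha)$ has height zero, and it vanishes at every common zero outside a set of weight zero. This proves the claim.

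The zeros of all the elements $\phi^j(c_1)-\alpha$ with $1\leq j\leq n-m$ have total weight $O(d^{-m})$. Letting $m\to\infty$, we obtain a set $\Pi$ of simple zeros of $x-\alpha$, of weight $h(x)$, at which no other $\phi^j(c_1)$ with $1\leq j\leq n$ is congruent to $\alpha$. We may assume that $\Pi$ avoids $S_1$.

At a place of $\Pi$, exactly two points of $\phi^{-n}(\alpha)$ have the same reduction. So inertia there acts by at most one transposition. Lemma \ref{inertia}, with $\beta=\alpha$ and $l=n$, now shows that every transposition of siblings at level $n$ lies in the Galois group, for almost all $i$. Thus level $n$ is maximal. This contradicts the choice of $n$, and proves Theorem \ref{main}.
\end{proof}

We next check that little is lost by assuming admissibility.

\begin{proposition}\label{necessary}
Suppose that $\alpha$ is not postcritical and that $G_\infty(\phi,\alpha)$ has finite index in $\Aut(T_\infty)$. Then \textup{(a)} and \textup{(c)} hold. If moreover $\hc(\phi)>0$, and $\phi$ is a quadratic rational map or a cubic polynomial, then \textup{(b)} holds as well.
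\end{proposition}
\begin{proof}
Finite index is preserved by finite extensions of $K$. After such an extension, the Galois group of $\phi(x)=\beta$ over $K(\beta)$ embeds in the geometric monodromy group for every vertex $\beta$. This gives (a).

The point $\alpha$ is not periodic, since otherwise every level would contain a rational vertex. So a periodic curve $\Gamma$ through $(\alpha,\alpha)$ is not a fibre. We may assume that it is defined over $K$. It contains an infinite backward orbit $(\xi_j,\eta_j)$ of $(\alpha,\alpha)$ under an iterate of $\phi\times\phi$. If $\Gamma$ is not the diagonal, the two paths eventually separate. Since $G_\infty$ contains the stabilizer of some level, $[K(\xi_j,\eta_j):K(\xi_j)]$ is then unbounded. But it is bounded by the degree of $\Gamma$. This proves (c).

Finally, let $\gamma$ be a critical point of largest canonical height. It is simple, by (a). A relation as in (b) forces $j=n$, so it is a collision of the two critical points. Such a collision makes the index infinite; see \cite{Pink} and \cite[Proposition 3.3]{BT}.
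\end{proof}

Thus for quadratic rational maps and cubic polynomials with $\hc(\phi)>0$ over function fields, the index is either infinite or bounded in terms of $\rho$. For polynomials of any degree, the hypotheses can be made explicit and the bound made absolute.

\begin{corollary}\label{polynomials}
Let $\phi=x^d+a_{d-2}x^{d-2}+\dots+a_0\in K[x]$. Suppose that $\phi$ has $d-1$ distinct finite critical points, no two of which have the same image under an iterate of $\phi$. Suppose also that $0$ is neither periodic nor postcritical.
\begin{enumerate}
\item If $K=k(t)$ and some $a_j$ is non-constant, then $|\Aut(T_\infty):G_\infty(\phi,0)|$ is bounded in terms of $d$ alone.
\item If $K$ is a number field and Vojta's conjecture holds, then for all but finitely many such $\phi$ the index is bounded in terms of $d$ and $K$.
\end{enumerate}
\end{corollary}
\begin{proof}
Over $k(t)$, put $R_v=\max(1,\max_j|a_j|_v^{1/(d-j)})$. If $R_v>1$, rescaling the source by $R_v$ and the target by $R_v^d$ gives a centred polynomial whose reduction is not $x^d$. The reduction therefore has a nonzero critical value. So some critical point satisfies $|\phi(c)|_v=R_v^d$, and its local canonical height is $\log R_v$. Summing gives $\hc(\phi)\geq h(\phi)/d$. Over a number field, $\hc(\phi)\gg h(\phi)$ for all but finitely many $\phi$, by \cite{Ing}. In both cases $\rho$ is bounded.

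The monodromy group is transitive and generated by transpositions, so (a) holds. A critical point of largest canonical height satisfies (b). By \cite[Theorem 6.24]{MS}, a periodic curve that is not a fibre is, up to exchanging the coordinates, the graph of a polynomial $\psi$ commuting with an iterate $\phi^p$. Suppose that $\psi\neq x$ fixes the base point $\alpha$. If $\deg\psi\geq2$, then $\psi$ and $\phi$ have a common iterate \cite{Ritt}, so $\alpha$ is periodic. If $\psi$ is linear, then $\alpha$ is its only finite fixed point, so $\phi^p(\alpha)=\alpha$. Both cases are excluded, so (c) holds.
\end{proof}

For example, part (1) applies to $x^2+a(t)$ for every non-constant rational function $a$. We also obtain the arithmetic counterpart of the non-isotrivial cases of \cite[Theorem 1]{Hin}, with no stability hypothesis.

\begin{corollary}
Assume Vojta's conjecture. Let $K$ be a number field, let $p,q\in K[t]$ with $p-q$ non-constant, and put $\phi_a=(x-p(a))^2+q(a)$. There is a constant $C$ such that, for all but finitely many $a\in K$, either $0$ is periodic or postcritical for $\phi_a$, or
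\[\big|\Aut(T_\infty):G_\infty(\phi_a,0)\big|\leq C.\]
\end{corollary}
\begin{proof}
The map $\phi_a$ is conjugate to $x^2+q(a)-p(a)$. So $\hc(\phi_a)\asymp h(a)\asymp h(\phi_a)$ when $h(a)$ is large, and $\rho$ is bounded. Admissibility follows as in Corollary \ref{polynomials}.
\end{proof}

The dependence on $\rho$ in Theorem \ref{main} cannot be removed. If $\alpha=\phi^m(\beta)$ with $\beta\in K$, then level $m$ has at least $m+1$ orbits, so the index grows with $m$. It also grows when $K$ is replaced by $K_m$.

Several problems remain. The integer $n_0$ comes from a compactness argument, and we have no explicit value for it. In higher degree, condition (b) is sufficient but not always necessary. When (a) or (b) fails, one would like a uniform bound for the index in the iterated monodromy group, in the spirit of the question posed in \cite{BDGHT2}.

Finally, part (2) says nothing about its finitely many exceptions, so it stops short of Jones's conjecture in full. Lemma \ref{derivation} is uniform in $L$ only because the constants in Vojta's inequality vanish as the height tends to infinity. To run Step 4 for a single map over a number field, one would have to control those constants as the degree of $L$ grows.

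\end{document}
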